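\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\mO}{\mathcal O}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fP}{\mathfrak P}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pcr}{\mathrm{pcr}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
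\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The potentially crystalline locus of a $p$-adic local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the classical points at which a $\Z_p$-local system on a quasi-compact rigid space over a $p$-adic field is potentially crystalline are exactly the classical points of a quasi-compact open subset. On the complement of a normal crossing divisor, this locus is quasi-compact unless it contains a punctured disc running into the boundary, along which the local system extends. We also decide the same question for the other Jordan types of the monodromy operator. They form a constructible stratification on curves and in families satisfying weight--monodromy, but not on surfaces in general. The positive results follow from a formula which expresses the monodromy operator, \'etale locally, as a linear function of the valuations of finitely many units.
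\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Main results on the potentially crystalline locus}

This paper describes the set of points at which a $p$-adic local system has potentially good reduction. Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, with perfect residue field $k$ and uniformizer $\varpi$. Normalize the valuation of $\overline K$ by $v(p)=1$. The model for our results is the following theorem from \cite{IM}.

\begin{theorem*}[Imai--Mieda]
The adic space attached to a Shimura variety of preabelian type has a quasi-compact open subset whose classical points are those where the automorphic $\ell$-adic sheaves are potentially unramified (for $\ell\ne p$) or potentially crystalline (for $\ell=p$).
\end{theorem*}

Their proof uses degenerations of abelian varieties, but the conclusion makes sense for any local system.

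\begin{question}\label{q}
Let $\LL$ be a $\Z_p$-local system on a rigid space $X$ over $K$. When are the potentially crystalline points of $\LL$ the classical points of a quasi-compact open subset? If $X$ is quasi-compact and $\LL$ is de Rham, is the Jordan type of Fontaine's monodromy operator $N_x$ of $\LL_x$ a constructible function of $x$?
\end{question}

Two kinds of results bear on this. The first is local. Kisin \cite{Kis} proved that the fibers of an $\ell$-adic local system are locally constant for $\ell\neq p$, and Shimizu's theorem \cite{Shi} implies that the Jordan type of $N_x$ is constant near each classical point. As the classical points form a totally disconnected set, this gives no finiteness: it does not prevent the locus from being an open disc, or an infinite disjoint union of discs. The second kind decides when the locus is everything. Guo--Yang \cite{GY} proved pointwise criteria for crystallinity, and Diao--Yao \cite{DY} showed that for a semistable local system it suffices to test one point on each component of the special fiber. Our first result describes the locus itself, with no hypothesis on $\LL$ or on the singularities of $X$.

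\begin{theorem}\label{thm:A}
Let $X$ be a quasi-compact rigid space over $K$ and let $\LL$ be a $\Z_p$-local system on $X$. There is a unique quasi-compact open subset $X^{\pcr}\subset X$ such that a classical point $x$ lies in $X^{\pcr}$ if and only if $\LL_x$ is potentially crystalline.
\end{theorem}

By uniqueness, these subsets glue to an open subset $X^{\pcr}$ of any rigid space $X$. The next theorem says exactly when it is quasi-compact in the presence of a boundary. It applies in particular to every smooth algebraic variety. Write $\D$ for the closed unit disc and $\D^\times=\D-\{0\}$.

\begin{theorem}\label{thm:B}
Let $Y$ be a smooth quasi-compact rigid space over $K$, let $D\subset Y$ be a normal crossing divisor, and let $\LL$ be a de Rham $\Z_p$-local system on $X=Y-D$. Exactly one of the following holds.
\begin{enumerate}
\item $X^{\pcr}$ is quasi-compact.
\item Over a finite extension of $K$ there is a map $h:\D\to Y$ with $h^{-1}(D)=\{0\}$, such that $h^*\LL$ is potentially crystalline at all classical points of $\D^\times$ and extends to a local system on $\D$.
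\end{enumerate}
In particular, $X^{\pcr}$ is quasi-compact if $\LL$ has infinite local monodromy along every disc which meets $D$ only at its center.
\end{theorem}

The last hypothesis is the analogue of properness of the period map. Under it, all potentially crystalline points, over all finite extensions of $K$, stay a fixed distance away from the boundary.

\subsection*{Main results on Jordan types}

For a partition $\lambda$ of the rank of $\LL$, write $N_x\le\lambda$ if $N_x$ lies in the closure of the nilpotent orbit of type $\lambda$. Theorem \ref{thm:A} concerns the zero orbit. The other orbits behave differently.

\begin{theorem}\label{thm:C}
Let $\LL$ be a de Rham $\Z_p$-local system on a smooth quasi-compact rigid space $X$ over $K$.
\begin{enumerate}
\item If $\dim X=1$, then each set $\{x:N_x\le\lambda\}$ is the set of classical points of a quasi-compact open subset.
\item The same holds in any dimension if $k$ is finite and all the $\LL_x$ are monodromy-pure of a fixed weight.
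\item There is an example of rank $4$ on a product of two annuli in which one of these sets is not the set of classical points of any constructible subset.
\end{enumerate}
\end{theorem}

Purity is recalled in \S\ref{sec:jordan}. Part (2) is analogous to the theorem of Cattani--Kaplan \cite{CK} on monodromy cones. It applies to abelian schemes and, by \cite{BKV}, to families of smooth complete intersections in projective space. Together, Theorems \ref{thm:A}--\ref{thm:C} answer Question \ref{q} for quasi-compact spaces and for smooth algebraic varieties.

\subsection*{A formula for the monodromy operator}

The positive results above come from the following statement and its proof.

\begin{theorem}\label{thm:D}
Let $X=Y-D$ and $\LL$ be as in Theorem \ref{thm:B}. There is a finite, jointly surjective family of \'etale maps
\[
f:U\times(\D^\times)^m\longrightarrow X,\qquad U\text{ affinoid},\quad m\ge0,
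\]
each with the following property. There are finitely many units $t_i\in\mO(U)^\times$ and matrices $n_i,r_1,\dots,r_m$ over $\overline K$ such that, for every classical point $(y,s)$, the operator $N_{f(y,s)}$ is conjugate to
\begin{equation}\label{eq:main}
\sum_i v(t_i(y))\,n_i+\sum_{j=1}^m v(s_j)\,r_j .
\end{equation}
If $D=\emptyset$, one can take $m=0$.
\end{theorem}

The vanishing of \eqref{eq:main} is a linear condition on rational numbers, so it is given by equations $|g|=1$ for monomials $g$. Other rank conditions are nonlinear, and this is the source of Theorem \ref{thm:C}(3).

We outline the proof. By Du's relative $p$-adic monodromy theorem \cite{Du}, the local system comes \'etale locally from a log $F$-isocrystal on a semistable model. We extend each residue of the isocrystal to a horizontal endomorphism of $D_{\dR}(\LL)$ on the tube of the corresponding component, and we show that $N_x$ is a combination of these endomorphisms. A horizontal endomorphism has constant rank, so one can compute at a single point of the deepest stratum.

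Near $D$ this does not suffice, since a punctured neighborhood needs infinitely many such models. Here we use that $N_x$ is a canonical endomorphism, and not only a conjugacy class. After subtracting the contribution of the residue along $D$, the local formulas descend to a single horizontal section. The result, Proposition \ref{prop:disc}, is a counterpart for $N_x$ of Schmid's nilpotent orbit theorem.

\begin{remark}
Question \ref{q} is our formulation, for general local systems, of the problem treated in \cite{IM}. The deepest input is Du's theorem, which is a recent preprint; the case of curves is due to Diao--Moon--Yao \cite{DMY}. The constancy of monodromy along a component of the special fiber is due to Diao--Yao \cite[Theorem 1.9]{DY} and, for $F$-isocrystals, also follows from \cite{GY}. We use this principle on all strata at once. The description of $N$ by residues goes back to Hyodo--Kato, and to Coleman--Iovita \cite{CI} for curves with coefficients. The new points are the uniform formula \eqref{eq:main} up to the boundary, its consequences, and the counterexample.
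\end{remark}

\subsection*{Conventions}
Rigid spaces are quasi-separated and are viewed as adic spaces. A subset of a quasi-compact rigid space is \emph{constructible} if it is a Boolean combination of quasi-compact opens. Such a subset is determined by its classical points \cite[\S4]{Hub93}, and \'etale maps are open \cite[Proposition 1.7.8]{Hub96}. By $\{|t|<1\}$ we mean the union of the sets $\{|t|\le\rho\}$ for $\rho<1$.

We use two results of Liu--Zhu \cite{LZ}. On a connected smooth space, a local system which is de Rham at one classical point is de Rham. The vector bundle with connection $D_{\dR}(\LL)$ commutes with pullback.

\section{Monodromy on a semistable chart}\label{sec:chart}

In this section we compute $N_x$ on the generic fiber of a semistable formal scheme. This gives Theorem \ref{thm:D} when $D=\emptyset$.

\subsection{Setup and notation}

Let $V$ be a de Rham representation of the Galois group of a finite extension $K'/K$. It is potentially semistable \cite{Ber}. We transport its monodromy operator, normalized by $v(p)=1$, to $D_{\dR}(V)$. A change of the branch of the logarithm changes the comparison map by $\exp(cN)$, so the resulting element of $\End_{K'}D_{\dR}(V)$ is canonical. It is compatible with finite extensions of $K'$, and it vanishes exactly when $V$ is potentially crystalline. For a de Rham local system we thus obtain
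\[
N_x\in\End\big(D_{\dR}(\LL)_x\big)
\]
at each classical point $x$. The sign convention for $N$ is fixed by Proposition \ref{prop:dict}(2).

\begin{definition}
A \emph{chart} is an affine formal scheme $\fU$ with an \'etale map to
\[
\Spf\mO_K\langle t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}\rangle/(t_0\cdots t_r-\varpi).
\]
Let $U$ and $Z$ be its generic and special fibers. For nonempty $I\subset\{0,\dots,r\}$, put
\[
Z_I=\{t_i=0\text{ for }i\in I\}\subset Z,\qquad U_I=\{|t_i|<1\text{ for }i\in I\}\subset U.
\]
Let $J=\{i:Z_i\ne\emptyset\}$. The chart is \emph{tight} if $Z_I$ is nonempty and connected for every nonempty $I\subset J$.
\end{definition}

Every closed point $z\in Z$ has a tight neighborhood: remove the connected components of the $Z_I$ which do not contain $z$, and pass to an affine open. In a tight chart, $U_I$ is connected for all nonempty $I\subset J$. Indeed, the completion of $\fU$ along $Z_I$ is regular, so every idempotent on $U_I$ is a formal function \cite[Theorem 7.4.1]{dJ}.

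\begin{proposition}\label{prop:cover}
Let $\LL$ be a de Rham $\Z_p$-local system on a smooth quasi-compact rigid space $X$. There are finitely many tight charts over finite extensions of $K$, and jointly surjective \'etale maps $U\to X$ from their generic fibers, such that $\LL|_U$ is semistable.
\end{proposition}

\begin{proof}
As explained in \cite[\S1]{Du}, this is a combination of three theorems. By \cite[Theorem 1.4]{Du}, each point of $X$ has an open neighborhood with a finite \'etale cover on which $\LL$ is semistable at all classical points. By \cite{Har}, a smooth quasi-compact rigid space has, after a finite extension of $K$, an \'etale cover by the generic fiber of a quasi-compact strictly semistable formal scheme. By \cite[Theorem 1.1]{GY}, a local system on such a generic fiber which is semistable at all classical points is semistable. Finally, cover the formal schemes by tight charts.
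\end{proof}

\subsection{Semistable local systems and log connections}

Fix a chart $\fU$. Choose an affine $p$-adic formal scheme $\fP$, \'etale over $\Spf W(k)\langle t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}\rangle$, in which $Z$ is the locus $p=t_0\cdots t_r=0$. Let $\varphi$ be the Frobenius lift with $\varphi(t_i)=t_i^p$. In the generic fiber of $\fP$, put
\[
T=\{|t_0\cdots t_r|<1\},\qquad T_i=\{|t_i|<1\},\qquad Q_i=\{t_i=0\}.
\]
By formal \'etaleness, the coordinates define a map $U\to T$, and they identify $T_i$ with the product of the affinoid $Q_i$ and the open unit disc.

Let $x\in U$ be a classical point. Let $K'$ be its residue field, with residue field $k'$, uniformizer $\varpi'$ and absolute ramification index $e$. Put $m_i=e\,v(t_i(x))\in\Z_{\ge0}$. Lifting coordinates along the surjection $W(k')[[w]]\to\mO_{K'}$, $w\mapsto\varpi'$, extends $x$ to a map
\[
\tilde x:\Spf W(k')[[w]]\longrightarrow\fP,\qquad \tilde x^*t_i=w^{m_i}\cdot(\text{unit}).
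\]
It induces a map from the open unit disc to $T$.

A semistable local system is, by definition, associated with a log $F$-isocrystal on $Z$. We recall the standard description of this object in coordinates.

\begin{proposition}\label{prop:dict}
Let $\LL$ be semistable on $U$. There is a vector bundle $E$ on $T$ with an integrable connection $\nabla$, having log poles along the $Q_i$, and a horizontal isomorphism $\Phi:\varphi^*E\to E$, with the following properties.
\begin{enumerate}
\item The pullback of $(E,\nabla)$ to $U$ is $D_{\dR}(\LL)$.
\item For $x$ and $\tilde x$ as above,
$\tilde x^*(E,\nabla)\cong(D_{\st}(\LL_x)\otimes\mO,\ d+eN\dlog w)$.
At $w=\varpi'$ this gives the comparison $D_{\st}(\LL_x)\otimes K'\cong D_{\dR}(\LL_x)$ attached to $\varpi'$.
\item The $\varphi$-module $D_{\st}(\LL_x)$ is a scalar extension of the fiber of $(E,\Phi)$ at the Teichm\"uller lift of the specialization of $x$.
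\end{enumerate}
\end{proposition}

Here $E$ is the value of the isocrystal on the PD-envelope of $Z$ in $\fP$, extended to $T$ by Frobenius pullback. For association and for (1), see \cite[Definition 3.39, Remark 3.40, Proposition 3.46]{DLMS}. Parts (2) and (3) express the compatibility of association with pullback to $\Spf\mO_{K'}$, where it recovers Fontaine's $D_{\st}$.

\subsection{Extending the residues}

We use the following classical normal form; compare \cite[\S3.2]{Ked}.

\begin{lemma}\label{lem:normal}
Let $S$ be a smooth affinoid with a normal crossing divisor $S'$, possibly empty. Let $E$ be a vector bundle on $S\times\D$ with an integrable connection having log poles along $S'\times\D$ and along $t=0$. Let $(E_0,\nabla_0)$ be its restriction to $t=0$, and suppose that the residue $R\in\End(E_0)$ is nilpotent. Then for small $\epsilon>0$,
\[
(E,\nabla)\cong(\mathrm{pr}^*E_0,\ \nabla_0+R\dlog t)\quad\text{on }|t|\le\epsilon .
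\]
In this presentation every horizontal endomorphism is independent of $t$. In particular, $R$ extends uniquely to a horizontal endomorphism on $|t|\le\epsilon$.
\end{lemma}

\begin{proof}
After shrinking the disc, identify $E$ with $\mathrm{pr}^*E_0$ and write $\nabla(t\partial_t)=t\partial_t+R+\sum_{j\ge1}A_jt^j$. A gauge transformation $G=1+\sum_{n\ge1}G_nt^n$ removes the $A_j$ if
\[
(n+\ad R)\,G_n=-\sum_{j=1}^nA_jG_{n-j}.
\]
Since $\ad R$ is nilpotent, $n+\ad R$ has an inverse of norm at most $C|n|^{-c}$, with $C,c$ independent of $n$. By induction, $|G_n|\le C_1^n|n!|^{-c}\le C_2^n$. So $G$ converges and is invertible on a smaller disc.

In the new presentation, integrability says that the coefficient of $t^n$ in each remaining component of $\nabla$ is killed by $n+\ad R$ for $n\ge1$. It is therefore zero. The same argument applies to the coefficients of a horizontal endomorphism.
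\end{proof}

\begin{lemma}\label{lem:residues}
Let $E$ be as in Proposition \ref{prop:dict} and let $i\in J$. The residue of $E$ along $Q_i$ extends uniquely to a horizontal endomorphism $N_i$ of $E|_{T_i}$. It is nilpotent and satisfies $N_i=p\,\Phi\circ\varphi^*N_i\circ\Phi^{-1}$. The endomorphisms $N_i$ and $N_j$ commute on $T_i\cap T_j$.
\end{lemma}

\begin{proof}
The residue of $\varphi^*E$ is $p$ times the pullback of the residue of $E$. Hence the $n$-th coefficient $c_n\in\mO(Q_i)$ of the characteristic polynomial of the residue satisfies $c_n=p^n\varphi^*c_n$. Taking supremum norms gives $c_n=0$ for $n\ge1$, so the residue is nilpotent.

Lemma \ref{lem:normal} defines $N_i$ on $|t_i|\le\epsilon$, and it gives uniqueness on every larger radius. If $N_i$ is defined on $|t_i|\le\rho$, then $p\,\Phi\circ\varphi^*N_i\circ\Phi^{-1}$ is a horizontal extension of the residue to $|t_i|\le\rho^{1/p}$. Iterating, we obtain $N_i$ on $T_i$ together with the stated relation.

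A high power of $N_i$ is horizontal and vanishes on $Q_i$, so it is zero. Likewise $[N_i,N_j]$ is horizontal, and it vanishes on $t_i=0$ because horizontal endomorphisms commute with residues. So it is zero too.
\end{proof}

\subsection{The monodromy formula}

We also write $N_i$ for the induced horizontal endomorphism of $D_{\dR}(\LL)$ on $U_i$.

\begin{proposition}\label{prop:formula}
Let $\LL$ be semistable on $U$. For a classical point $x\in U$, put $I(x)=\{i:v(t_i(x))>0\}$. Then
\[
N_x=\sum_{i\in I(x)}v(t_i(x))\,N_i(x)\quad\text{in }\End\big(D_{\dR}(\LL)_x\big).
\]
\end{proposition}

\begin{proof}
For $i\in I(x)$, the map $\tilde x$ sends the open disc into $T_i$ and its center into $Q_i$. So $\sum_{i\in I(x)}m_i\,\tilde x^*N_i$ is a horizontal endomorphism of $\tilde x^*E$, and its value at $w=0$ is the residue of $\tilde x^*E$. By Proposition \ref{prop:dict}(2) and the uniqueness in Lemma \ref{lem:normal}, it is the constant endomorphism $eN$. Evaluate at $w=\varpi'$ and divide by $e$.
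\end{proof}

Suppose now that the chart is tight, and fix a classical point $y_0\in U_J$.

\begin{corollary}\label{cor:rigid}
Let $R_1,\dots,R_m$ be horizontal endomorphisms of $D_{\dR}(\LL)$ on $U$. Put $n_i=N_i(y_0)$ and $r_j=R_j(y_0)$. For every classical point $y\in U$, every $b\in\Q^m$ and every $n\ge1$, the $n$-th powers of
\[
N_y+\sum_jb_jR_j(y)\qquad\text{and}\qquad\sum_{i\in J}v(t_i(y))\,n_i+\sum_jb_jr_j
\]
have the same rank.
\end{corollary}

\begin{proof}
Put $I=I(y)$ and $a_i=v(t_i(y))$. The endomorphism $F=\sum_{i\in I}a_iN_i+\sum_jb_jR_j$ is horizontal on the connected smooth space $U_I$, which contains both $y$ and $y_0$. The two operators in the statement are $F(y)$ and $F(y_0)$. The cokernel of $F^n$ is a coherent sheaf with a connection in characteristic zero, hence locally free. So $F^n$ has constant rank.
\end{proof}

\section{Monodromy near a normal crossing divisor}\label{sec:boundary}

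We now prove Theorem \ref{thm:D} in general, beginning with the punctured disc.

\subsection{Recollections}\label{ss:recall}

Let $S$ be a smooth affinoid and let $\LL$ be a de Rham local system on $S\times(\D^\times)^m$. Its geometric monodromy along each divisor $s_j=0$ is quasi-unipotent by Grothendieck's argument, since the $p$-adic cyclotomic character of a finite extension of $K$ has infinite image. It therefore becomes unipotent after a Kummer cover $s_j\mapsto s_j^n$. For unipotent monodromy we use the following facts.
\begin{itemize}
\item[(a)] $D_{\dR}(\LL)$ has a canonical extension to a vector bundle on $S\times\D^m$ with an integrable log connection, whose residues are nilpotent \cite[Theorems 3.2.7 and 3.2.12]{DLLZ}.
\item[(b)] On a punctured disc, if the residue of this extension is zero, then $\LL$ extends to the disc \cite[Theorem 5.7]{OSZ}.
\end{itemize}
By (a) and $m$ applications of Lemma \ref{lem:normal}, after shrinking and rescaling the discs we have
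\begin{equation}\label{eq:normalform}
D_{\dR}(\LL)=\Big(\mathrm{pr}^*H,\ \nabla_H+\sum_jR_j\dlog s_j\Big).
\end{equation}
Here $(H,\nabla_H)$ is a vector bundle with integrable connection on $S$, and the $R_j$ are nilpotent horizontal endomorphisms of $H$.

We also need residues on annuli.

\begin{lemma}\label{lem:annulus}
Let $B$ be an open or closed annulus with coordinate $t$. Let $\rho,\rho'$ be nilpotent endomorphisms of vector spaces $V,V'$. Every horizontal map
\[
(V\otimes\mO_B,\ d+\rho\dlog t)\longrightarrow(V'\otimes\mO_B,\ d+\rho'\dlog t)
\]
is constant and intertwines $\rho$ and $\rho'$.
\end{lemma}

\begin{proof}
Its Laurent coefficients satisfy $nG_n+\rho'G_n-G_n\rho=0$, and the operator $G\mapsto\rho'G-G\rho$ is nilpotent.
\end{proof}

Thus if a connection $M$ on $B$ admits such a presentation, then $\rho$ is a well-defined endomorphism $\res_t(M)$ of $M$.

\subsection{The punctured disc}

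\begin{proposition}\label{prop:disc}
Let $\LL$ be a de Rham local system on $\D^\times$ with $D_{\dR}(\LL)=(H\otimes\mO,\ d+R\dlog s)$, where $R\in\End_K(H)$ is nilpotent. There is $N^\circ\in\End_K(H)$ such that
\[
N_x=N^\circ+v(s(x))\,R\quad\text{for all classical points }x\in\D^\times .
\]
\end{proposition}

\begin{proof}
Put $M=D_{\dR}(\LL)$ and $F(x)=N_x-v(s(x))R$. It suffices to show that $F$ is constant on each closed annulus $A\subset\D^\times$ centered at $0$. Cover $A$ by tight charts $U\to A$ as in Proposition \ref{prop:cover}. We claim that on each $U$, the function $F$ is given by a horizontal section of $\End(M)$.

Write $\varpi$ for the uniformizer of the field over which the chart is defined. The formal scheme $\fU$ is regular, the $Z_i$ for $i\in J$ are the irreducible components of $Z$, and $s$ is a unit on $U$. Therefore
\[
s=g\prod_{i\in J}t_i^{c_i},\qquad g\in\mO(\fU)^\times,\quad c_i\in\Z .
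\]
Put $N_i'=N_i-c_iR$, which is horizontal on $U_i$. Proposition \ref{prop:formula} gives
\begin{equation}\label{eq:F}
F(x)=\sum_{i\in I(x)}v(t_i(x))\,N_i'(x),\qquad\text{where}\quad\sum_{i\in I(x)}v(t_i(x))=v(\varpi).
\end{equation}
If $J$ has one element, the claim follows at once.

Otherwise $J=\{0,1\}$. Then $U=U_0\cup U_1$, and $B=U_0\cap U_1$ is the tube of the unique node. It is an open annulus with coordinate $t_1$, over an unramified extension of the base field. We compute $\res_{t_1}(M|_B)$ in two ways.

First, on $B$ we have $s=\gamma\,t_1^{c_1-c_0}(1+h)$, with $\gamma$ constant and $|h|<1$. The gauge transformation $\exp(-R\log(1+h))$ commutes with $R$ and brings the connection to the form $d+(c_1-c_0)R\dlog t_1$. So the residue is $(c_1-c_0)R$.

Second, consider the connection $\nabla'=\nabla-N_0\dlog t_0-N_1\dlog t_1$ on $E$ over the open bidisc $T_0\cap T_1$. By Lemma \ref{lem:residues}, it has no poles, it is integrable, and $\Phi$ is horizontal for it. It is trivial on a small bidisc, and hence on the whole bidisc by repeated Frobenius pullback. The endomorphisms $N_0$ and $N_1$ are $\nabla'$-horizontal, so they are constant in this trivialization. Since $\dlog t_0=-\dlog t_1$ on $B$, the residue is $N_1-N_0$.

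Comparing the two answers gives $N_0'=N_1'$ on $B$. These endomorphisms glue to a horizontal endomorphism $N'$ on $U$, and \eqref{eq:F} says that $F=v(\varpi)N'$. This proves the claim.

The sections obtained on two charts agree on their fiber product over $A$, because that space is reduced and both sections take the value $F(x)$ at each classical point. By \'etale descent, $F$ is a horizontal section of $\End(M)$ on $A$. It is constant by Lemma \ref{lem:annulus}.
\end{proof}

\begin{corollary}\label{cor:disc}
Let $\LL$ be a $\Z_p$-local system on $\D^\times$ which is potentially crystalline at a sequence of classical points tending to $0$. Then it is potentially crystalline at all classical points near $0$, and its pullback under some map $s\mapsto s^n$ extends to $\D$.
\end{corollary}

\begin{proof}
The local system is de Rham. After a Kummer cover and shrinking, the monodromy is unipotent and \eqref{eq:normalform} holds. By Proposition \ref{prop:disc}, $N^\circ+bR=0$ for infinitely many $b\in\Q$. So $N^\circ=R=0$, and \S\ref{ss:recall}(b) applies.
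\end{proof}

\begin{remark}
If $\LL$ is crystalline at every classical point of $\D^\times$, then $\LL$ itself extends, by \cite[Theorem 1.6]{DY}. Under the weaker hypothesis above the Kummer cover is needed, as the quadratic character of $\sqrt s$ shows.
\end{remark}

\subsection{Proof of Theorem \ref{thm:D}}

Each point of the adic space $Y$ is the image of a point of $S\times\{0\}$ under an \'etale map $S\times\D^m\to Y$, where $S$ is a smooth affinoid and $D$ pulls back to $s_1\cdots s_m=0$. Pass to a Kummer cover and shrink the discs so that \eqref{eq:normalform} holds. The image in $Y$ is still an open neighborhood of the given point, and the map is still \'etale over $X$. Since $Y$ is quasi-compact, finitely many such maps $S\times(\D^\times)^m\to X$ cover $X$.

Fix one of them. Apply Proposition \ref{prop:disc} to one coordinate $s_j$ at a time, over a field of definition of the others. We get
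\[
N_{(y,s)}=N_{(y,\mathbf 1)}+\sum_jv(s_j)\,R_j(y)\quad\text{in }\End(H_y\otimes\overline K),
\]
where $\mathbf 1=(1,\dots,1)$. The restriction of $\LL$ to $S\times\{\mathbf 1\}$ is de Rham, with associated connection $(H,\nabla_H)$. Cover $S$ by tight charts $U$ on which this restriction is semistable, using Proposition \ref{prop:cover}. Now apply Corollary \ref{cor:rigid} with $b_j=v(s_j)$. It shows that the powers of $N_{(y,s)}$ have the same ranks as the powers of \eqref{eq:main}. As $N_{(y,s)}$ is nilpotent, the two are conjugate. \qed

\section{The potentially crystalline locus}\label{sec:locus}

We deduce Theorems \ref{thm:A} and \ref{thm:B}. Consider one of the maps $f$ just constructed, and let
\[
\Lambda=\Big\{(a,b)\in\Q^J\times\Q^m:\ \sum a_in_i+\sum b_jr_j=0\Big\}.
\]
This is a $\Q$-subspace, although the matrices have entries in $\overline K$. Choose finitely many integral linear forms $(\alpha,\beta)$ which define it, and put
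\begin{equation}\label{eq:W}
W_f=\big\{\,|t^\alpha s^\beta|=1\text{ for all these }(\alpha,\beta)\,\big\}\subset U\times(\D^\times)^m .
\end{equation}
This subset is open, and it is an affinoid if $m=0$. By Theorem \ref{thm:D}, its classical points are exactly the potentially crystalline points of $f^*\LL$.

\subsection{Proof of Theorem \ref{thm:A}}

Uniqueness holds because a quasi-compact open is determined by its classical points.

Suppose first that $X$ is smooth. A connected component on which $\LL$ is not de Rham has no potentially crystalline point, so we may assume that $\LL$ is de Rham. Apply Theorem \ref{thm:D} with $D=\emptyset$ and put $X^{\pcr}=\bigcup_ff(W_f)$. This is a quasi-compact open. The fiber of an \'etale map over a classical point consists of classical points, and the maps $f$ are jointly surjective. So $X^{\pcr}$ has the required classical points.

In general, choose a proper surjection $\pi:X'\to X$ with $X'$ smooth \cite{Tem}. The two preimages of $(X')^{\pcr}$ in $X'\times_XX'$ are quasi-compact opens with the same classical points, so they coincide. Hence $(X')^{\pcr}$ is a union of fibers of $\pi$. Its image is quasi-compact, and it is open because $\pi$ is closed. Every classical point of $X$ lifts to a classical point of $X'$, so this image is the required subset. \qed

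\subsection{Proof of Theorem \ref{thm:B}}

If $X^{\pcr}$ is quasi-compact, its preimage under a map $h$ as in (2) is a quasi-compact open subset of $\D^\times$. It then misses all points near $0$. So (1) and (2) exclude each other.

For each map $f$ of Theorem \ref{thm:D} we have $f^{-1}(X^{\pcr})=W_f$, as one sees on quasi-compact opens by comparing classical points. Suppose that $X^{\pcr}$ is not quasi-compact. Then some $W_f$ is not quasi-compact. In particular it is nonempty, and the rational polyhedron
\[
\Big\{(a,b)\in\Lambda\otimes\R:\ a_i\ge0,\ \sum a_i=v(\varpi),\ b_j\ge0\Big\}
\]
is unbounded. (Here $\varpi$ is the uniformizer belonging to the chart.) The coordinates $a_i$ are bounded, so $\Lambda$ contains a nonzero vector $(0,b)$ with $b\in\Z_{\ge0}^m$.

Choose a classical point $(y,s)\in W_f$. Over its residue field define
\[
h(w)=f\big(y,\ s_1w^{b_1},\dots,s_mw^{b_m}\big).
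\]
By the construction of $f$, this extends to a map $\D\to Y$ with $h^{-1}(D)=\{0\}$. At a classical point $w\ne0$, the vector of valuations differs from that of $(y,s)$ by $v(w)(0,b)$, so it lies in $\Lambda$. Thus $h^*\LL$ is potentially crystalline at all classical points of $\D^\times$. By Corollary \ref{cor:disc}, it extends to $\D$ after replacing $h(w)$ by $h(w^n)$. This is (2). \qed

\section{Jordan types}\label{sec:jordan}

It remains to prove Theorem \ref{thm:C}. Cover $X$ as in Proposition \ref{prop:cover}. As in \S\ref{sec:locus}, it suffices to prove (1) and (2) on each tight chart $U$. Put
\[
\Delta=\Big\{a\in\Q^J_{\ge0}:\sum a_i=v(\varpi)\Big\},\qquad
\Delta_\lambda=\Big\{a\in\Delta:\sum a_in_i\le\lambda\Big\}.
\]
By Corollary \ref{cor:rigid}, we have $N_x\le\lambda$ if and only if $(v(t_i(x)))_i\in\Delta_\lambda$. The set $\Delta_\lambda$ is cut out in $\Delta$ by polynomial equations.

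\subsection{Curves}

If $\dim X=1$, then $\Delta$ is a point or a segment. So $\Delta_\lambda$ is finite or equal to $\Delta$. The locus in $U$ is accordingly a finite union of affinoids on which the $|t_i|$ are constant, or all of $U$. This proves (1).

\subsection{Pure families}

Let $k$ be finite. A de Rham representation is \emph{monodromy-pure of weight $w$} if, in its Weil--Deligne representation, the Frobenius eigenvalues on the $j$-th graded piece of the monodromy filtration are Weil numbers of weight $w+j$. In that case $w$ and the Frobenius weights determine the Jordan type of $N$.

Let $I\subset J$ be nonempty. Choose a closed point $z\in Z_I$ lying on no other component of $Z$. The tube of $z$ is, over an unramified extension, the product of an open polydisc with $\{|t_i|<1,\ \prod_{i\in I}t_i=\varpi\}$, after multiplying one $t_i$ by a unit. Hence every $a\in\Delta$ with support $I$ is the vector of valuations of a classical point specializing to $z$.

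By Proposition \ref{prop:dict}(3), all these points have the same Frobenius weights. By purity, the Jordan type of $\sum a_in_i$ is constant on each open face of $\Delta$. So $\Delta_\lambda$ is a union of open faces. Being defined by polynomial equations, it is a union of closed faces. The closed face with index set $I$ corresponds to the affinoid $\{|t_j|=1\text{ for }j\notin I\}$. This proves (2).

\subsection{Nonlinear strata}

\begin{construction}\label{con}
Let $A_0,\dots,A_d\in M_n(\Z)$, and let $X=\{|p|\le|z_l|\le1\text{ for }1\le l\le d\}$. The units
\[
q_{ij}=p^{(A_0)_{ij}}\prod_{l=1}^dz_l^{(A_l)_{ij}}
\]
define a $1$-motive $[\Z^n\to\mathbb G_m^n]$ over $X$. Its Tate module $\LL$ is the extension of $\Z_p^n$ by $\Z_p(1)^n$ given by the Kummer classes of the $q_{ij}$. Each $\LL_x$ is semistable, so $\LL$ is de Rham. We have $N_x^2=0$, and the rank of $N_x$ is the rank of
\[
\big(v(q_{ij}(x))\big)_{i,j}=A_0+\sum_lv(z_l(x))\,A_l .
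\]
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:C}(3)]
Take $d=n=2$ and
\[
(q_{ij})=\begin{pmatrix}p&z_1\\ z_1&z_2\end{pmatrix}.
\]
Then $N_x$ has rank at most one exactly when $v(z_2(x))=v(z_1(x))^2$. Suppose that these are the classical points of a constructible subset $\Sigma\subset X$.

For $(a,b)\in[0,1]^2$, let $\eta_{a,b}\in X$ be the Gauss point with $v(z_1)=a$ and $v(z_2)=b$. For $0\neq g\in\mO(X)$, the function $(a,b)\mapsto v(g(\eta_{a,b}))$ is the minimum of finitely many affine functions with rational coefficients. Every quasi-compact open of $X$ is a finite union of rational subsets. Hence
\[
P=\{(a,b)\in[0,1]^2:\eta_{a,b}\in\Sigma\}
\]
is a Boolean combination of rational polyhedra.

For rational $(a,b)$, the affinoid $\{v(z_1)=a,\ v(z_2)=b\}$ contains $\eta_{a,b}$. Its classical points show that it lies in $\Sigma$ if $b=a^2$, and that it is disjoint from $\Sigma$ otherwise. So the rational points of $P$ are exactly those of the parabola $b=a^2$. In particular $P$ is infinite, so it contains a segment with distinct rational endpoints. The rational points of that segment cannot all lie on the parabola, which is a contradiction.
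\end{proof}

\begin{remark}
Every polynomial over $\Q$ is, up to a nonzero constant, the determinant of a matrix of affine-linear forms over $\Z$ \cite{Val}. Construction \ref{con} therefore realizes the rational points in $[0,1]^d$ of any hypersurface over $\Q$ as the set of valuations of a locus $\{N_x\le\lambda\}$. So the description of these loci by polynomial equations in the valuations cannot be improved in general.
\end{remark}

\begin{thebibliography}{DLMS}

\bibitem[Ber]{Ber} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).

\bibitem[BKV]{BKV} F.~Binda, H.~Kato, A.~Vezzani, \emph{On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.

\bibitem[CK]{CK} E.~Cattani, A.~Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).

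\bibitem[CI]{CI} R.~Coleman, A.~Iovita, \emph{Hidden structures on semistable curves}, Ast\'erisque 331 (2010).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[DLLZ]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu, X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[DMY]{DMY} H.~Diao, Y.~S.~Moon, Z.~Yao, \emph{A $p$-adic monodromy theorem for curves}, arXiv:2609.11106.

\bibitem[DY]{DY} H.~Diao, Z.~Yao, \emph{Monodromy and rigidity of crystalline local systems}, arXiv:2509.19813.

\bibitem[Du]{Du} H.~Du, \emph{$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy}, arXiv:2612.02411.

\bibitem[DLMS]{DLMS} H.~Du, T.~Liu, Y.~S.~Moon, K.~Shimizu, \emph{Log prismatic $F$-crystals and purity}, arXiv:2404.19603.

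\bibitem[GY]{GY} H.~Guo, Z.~Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.

\bibitem[Har]{Har} U.~Hartl, \emph{Semi-stable models for rigid-analytic spaces}, Manuscripta Math. 110 (2003).

\bibitem[Hu1]{Hub93} R.~Huber, \emph{Continuous valuations}, Math. Z. 212 (1993).

\bibitem[Hu2]{Hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[IM]{IM} N.~Imai, Y.~Mieda, \emph{Potentially good reduction loci of Shimura varieties}, Tunis. J. Math. 2 (2020).

\bibitem[Ked]{Ked} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, I}, Compos. Math. 143 (2007).

\bibitem[Kis]{Kis} M.~Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).

\bibitem[LZ]{LZ} R.~Liu, X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

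\bibitem[OSZ]{OSZ} A.~Oswal, A.~Shankar, X.~Zhu, \emph{A $p$-adic analogue of Borel's theorem}, arXiv:2310.06104.

\bibitem[Shi]{Shi} K.~Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. 158 (2022).

\bibitem[Tem]{Tem} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).

\bibitem[Val]{Val} L.~Valiant, \emph{Completeness classes in algebra}, Proc. 11th ACM Symposium on Theory of Computing (1979).

\end{thebibliography}

\end{document}
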